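\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\D}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\partial}

\begin{document}
\title[Observability inequalities and rough conductivities]{Observability inequalities and rough conductivities: the sharp thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{observability inequality, heat equation, measurable set, spectral inequality, unique continuation}
\subjclass{Primary: 93B07, 35K05, 35B60}

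\begin{abstract}
This paper determines how much continuity a conductivity needs for the heat equation to be observable in dimension $n\ge3$. Observability from every space-time set of positive measure is proved for conductivities $\gamma A$, where the scalar $\gamma$ is of class $C^{1/2}$ and the matrix $A$ has modulus of continuity $o(r\log\frac1r)$. The condition on $A$ is necessary and sufficient in the scale of moduli of continuity. The Lebeau-Robbiano spectral inequality can fail as soon as the modulus is not Lipschitz. The exponent $\frac12$ is also sharp: there is a scalar conductivity, H\"older continuous of every order below $\frac12$, with a Dirichlet eigenfunction that vanishes on an open set. Applications to control problems are given.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain in $\Rn$, $n\ge2$, and let $T>0$. We study the heat equation
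\begin{equation}\label{heat}
\begin{cases}
\p_tu-\nabla\cdot(\gamma A\nabla u)=0,&\text{in }\Omega\times(0,T),\\
u=0,&\text{on }\p\Omega\times(0,T),\\
u(0)=u_0,&\text{in }\Omega.
\end{cases}
\end{equation}
The conductivity is written as the product of a scalar $\gamma$ and a symmetric matrix $A$, because the two factors need different amounts of regularity. Both are real, defined on $\Rn$ and independent of time, and
\[
\kappa_0^{-2}\le\gamma\le\kappa_0^2,\qquad \kappa_0^{-2}I\le A\le\kappa_0^2I,\qquad\text{for some }\kappa_0\ge1 .
\]
Let $P=\nabla\cdot(\gamma A\nabla\,\cdot\,)$, with the Dirichlet condition, and let $\mathcal E_\lambda$ be the spectral projection of $-P$ onto $[0,\lambda]$. Two estimates govern the control theory of \eqref{heat}. One is the observability inequality from a set $\D\subset\Omega\times(0,T)$,
\begin{equation}\label{obs}
\|u(T)\|_{L^2(\Omega)}\le C\int_{\D}|u(x,t)|\,dxdt,\quad\text{for all }u_0\in L^2(\Omega).
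\end{equation}
The other is the Lebeau-Robbiano spectral inequality from a set $\omega\subset\Omega$,
\begin{equation}\label{LR}
\|\mathcal E_\lambda f\|_{L^2(\Omega)}\le Ce^{C\sqrt\lambda}\|\mathcal E_\lambda f\|_{L^2(\omega)},\quad\text{for all }f\in L^2(\Omega),\ \lambda>0 .
\end{equation}

For open observation sets and regular coefficients, the theory goes back to \cite{LR,FI}. Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} proved \eqref{obs} for the Laplacian and every $\D$ of positive measure, starting from \eqref{LR}. Analytic coefficients were treated in \cite{EMZ}, and the Laplacian plus a bounded space-time potential in \cite{WZ}. Burq and Moyano \cite{BM} used the propagation of smallness of \cite{LM} to reach Lipschitz leading coefficients. Coefficients that are smooth on both sides of a smooth interface are also allowed \cite{LeRR}. In one dimension, bounded variation suffices \cite{FCZ}, and so does measurability \cite{AlE}. The question of the least regularity in higher dimensions is an old one; see \cite{Z}.

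For $n\ge3$, the known obstruction is the failure of unique continuation. It occurs for some matrices that are H\"older continuous of every order below one \cite{Pl,KM,Fi}, and for every modulus of continuity that violates the Osgood condition \cite{Ma}. Jeznach \cite{J} proved unique continuation under the Osgood condition, and also for scalar conductivities of class $C^\alpha$, $\alpha>\frac23$. Unique continuation gives approximate controllability, but it does not decide whether \eqref{obs} holds.

Our aim is to locate the thresholds for \eqref{obs} and \eqref{LR} themselves. For matrices, they differ from each other and from the threshold for unique continuation.

We use the following notation. A \emph{modulus} is a continuous, increasing, concave function $\mu$ on $[0,\infty)$ with $\mu(0)=0$. We put $\mu_A(r)=\sup_{|x-x'|\le r}|A(x)-A(x')|$, and write $A\in C^\mu$ when $\mu_A\le C\mu$. The ball of center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. Also, $\T=\R/2\pi\Z$ and $\|\cdot\|=\|\cdot\|_{L^2(\Omega)}$.

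The main results are the following.

\begin{theorem}\label{T1}
Let $\Omega$ be of class $C^1$ or convex. Suppose that
\begin{equation}\label{hyp}
\gamma\in C^{1/2}\qquad\text{and}\qquad\mu_A(r)=o\left(r\log\tfrac1r\right),\ \text{as }r\to0 .
\end{equation}
Then \eqref{obs} holds for each $T>0$ and each measurable $\D\subset\Omega\times(0,T)$ with $|\D|>0$, with $C=C(\Omega,\gamma,A,T,\D)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $n\ge3$ and $\gamma=1$. Let $\mathcal O\subset\Omega$ be a ball and $\mu$ a modulus with $\mu(r)/r\to\infty$ as $r\to0$. There is a uniformly elliptic $A\in C^\mu$, with $A=I$ outside $\mathcal O$, for which \eqref{LR} fails with $\omega=\Omega\setminus\mathcal O$. If moreover
\begin{equation}\label{big}
\limsup_{r\to0}\frac{\mu(r)}{r\log\frac1r}>0,
\end{equation}
then $A$ can be chosen so that, for every $T>0$,
\begin{equation}\label{fail}
\inf_{u_0\ne0}\ \frac{\sup_{0\le t\le T}\|u(t)\|_{L^2(\Omega\setminus\mathcal O)}}{\|u(T)\|}=0 .
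\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge3$ and $A=I$. There are a rectangular box $\Omega$ and a scalar conductivity $\gamma$, with
\[
|\gamma(x)-\gamma(x')|\le C|x-x'|^{1/2}\log^2\tfrac1{|x-x'|},\quad\text{when }|x-x'|\le\tfrac12,
\]
such that a Dirichlet eigenfunction of $P$ vanishes on a nonempty open set $\omega\subset\Omega$. In particular, \eqref{obs} fails with $\D=\omega\times(0,T)$ for every $T>0$.
\end{theorem}

Together with \cite{BM}, which gives \eqref{LR} for Lipschitz coefficients, these theorems yield a classification.

\begin{corollary}\label{C1}
Let $n\ge3$, and let $\mu$ be a modulus.
\begin{itemize}
\item[(i)] Let $\gamma=1$ and $\Omega$ be $C^1$ or convex. Then \eqref{obs} holds for all $A\in C^\mu$ and all $\D$ of positive measure if and only if $\mu(r)=o(r\log\frac1r)$.
\item[(ii)] Let $\gamma=1$ and $\Omega$ be smooth. Then \eqref{LR} holds for all $A\in C^\mu$ and all nonempty open $\omega$ if and only if $\mu(r)=O(r)$.
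\item[(iii)] Let $A=I$. Then \eqref{obs} holds for all convex $\Omega$, all $\gamma\in C^\alpha$ and all $\D$ of positive measure if and only if $\alpha\ge\frac12$.
\end{itemize}
\end{corollary}

When $A$ is log-Lipschitz, the equation in Theorem \ref{T2} is approximately controllable from every open set, although it is not null controllable from $\Omega\setminus\mathcal O$ in any time (Corollary \ref{C4}). Theorem \ref{T3} also gives a counterexample to unique continuation for $\nabla\cdot(\gamma\nabla v)=0$ (Remark \ref{R2}). We know of no earlier one with a H\"older continuous scalar conductivity. We make no claim of sharpness in the plane, and we do not decide the scalar moduli between $r^{1/2}$ and $r^{1/2}\log^2\frac1r$.

By Theorem \ref{T2}, the starting point \eqref{LR} of \cite{AEWZ} is not available under \eqref{hyp}. We replace it by an elliptic estimate for the vector of all time derivatives of a solution. Its proof combines three known ideas: regularization of the coefficients at a scale that depends on the frequency \cite{CDS}, Carleman inequalities with a right hand side in divergence form \cite{IP}, and the reduction of the doubling index on subcubes \cite{LM,LM2}. Star-shaped neighborhoods of the boundary and analyticity in time are used as in \cite{AEWZ}, and the telescoping series comes from \cite{LMi,PW}.

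Both counterexamples pass from one separated solution to another, as do those of \cite{Pl,KM,Ma,Fi,Me}. The new difficulty in Theorem \ref{T2} is that infinitely many such constructions must occupy the same region. We make each passage with a perturbation of rank one, which the later solutions can cross without noticing it. In Theorem \ref{T3}, a resonant oscillation of $\gamma$, in the spirit of \cite{CDS,CZ}, takes the place of anisotropy.

Sections \ref{S2}, \ref{S3} and \ref{S4} prove Theorems \ref{T1}, \ref{T2} and \ref{T3} respectively. Section \ref{S5} contains the applications, and Section \ref{S6} is an appendix with the proofs of two technical lemmas.

\section{Interior observability}\label{S2}

In this section the hypotheses of Theorem \ref{T1} are in force, and constants may depend on $\Omega$, $\gamma$ and $A$. The substitute for \eqref{LR} is the following.

\begin{theorem}\label{T4}
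Let $\omega\subset\Omega$ have positive measure. There is $\Lambda_0$ such that
\[
\|W\|_{L^2(\Omega)}\le e^{\Lambda^{5/6}}\|W\|_{L^2(\omega)},
\]
when $\Lambda\ge\Lambda_0$, $W\in H^1_0(\Omega;\ell^2)$ and $|PW|\le\Lambda|W|$ in $\Omega$.
\end{theorem}

We begin with a Carleman inequality, proved in Section \ref{S6}. Given $K\ge2$, define $\beta$ by $(4K)^\beta=2$. For $\frac1K\le\rho\le\frac12$, fix a smooth, radially nonincreasing function $\phi$ with
\[
\phi=\beta^{-1}|x|^{-\beta}\ \text{ for }|x|\ge\rho/2,\qquad\phi\le\beta^{-1}(\rho/4)^{-\beta},
\]
and with derivatives bounded in terms of $K$. Write
\[
[w]_V^2=\int_Ve^{2\tau\phi}\left(\tau^3w^2+\tau|\nabla w|^2\right)dx .
\]

\begin{lemma}\label{carl}
There are $\delta>0$ and $C$, depending on $n$ and $K$, with the following property. Let $U\subset B_1$ be open and star-shaped with respect to every point of $B_\rho$, and let $\tau\ge C$. Suppose that, for some smooth symmetric matrix $A_1$,
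\[
|A_1-I|+|\nabla A_1|+\tau^{1/2}|A-A_1|\le\delta\ \text{ in }B_1,\qquad\|\gamma-1\|_{C^{1/2}(B_2)}\le\delta .
\]
If $w\in H^1_0(U)$ and $\nabla\cdot(\gamma A\nabla w)=f+\nabla\cdot F$ in $U$, with $f$ and $F$ in $L^2(U)$, then
\begin{equation}\label{carleq}
[w]_U^2\le C\int_Ue^{2\tau\phi}\left(f^2+\tau^2|F|^2\right)dx+C[w]^2_{B_{\rho/2}} .
\end{equation}
\end{lemma}

In the next three lemmas, $W$ is as in Theorem \ref{T4}, extended by zero, and $\|W\|=1$. Fix an integer $\kappa\ge16\kappa_0^4+n$ and set
\[
m(x,r)=\|W\|_{L^2(B_r(x))},\qquad r_*=\frac1{\e\log\Lambda}.
\]
The number $\e>0$ will be fixed in Lemma \ref{chain}. It affects how large $\Lambda$ must be, but not the constants in the estimates.

\begin{lemma}\label{three}
For each $K\ge\kappa^2$ there is $C_K$ such that the following holds for large $\Lambda$. Suppose that $\kappa r_1\le r_2$, $\kappa r_2\le r_3\le\min\{Kr_1,r_*\}$, and $\Omega\cap B_{r_3}(x)$ is star-shaped with respect to every point of $B_{r_1}(x)$. If $C_K(1+\Lambda r_3^2)^{2/3}\le\s\le\Lambda$, then
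\[
m(x,r_3)\le(r_3/r_2)^{\s}m(x,r_2)\quad\text{implies}\quad m(x,r_2)\le(r_2/r_1)^{7\s}m(x,r_1).
\]
\end{lemma}

\begin{proof}
Change variables by $\xi\mapsto x+\kappa_0^{-1}r_3A(x)^{1/2}\xi$ and divide the equation by $\gamma(x)$. Put $\rho=r_1/r_3$ and $\rho_2=\kappa_0^2r_2/r_3$. The images of $B_\rho$ and $B_1$ lie in $B_{r_1}(x)$ and $B_{r_3}(x)$, and the image of $B_{\rho_2}$ contains $B_{r_2}(x)$.

Let $A_1$ be the mollification of the new matrix $A$ at the scale $\Lambda^{-1/2}$. By \eqref{hyp},
\begin{equation}\label{moll}
|\nabla A_1|+\Lambda^{1/2}|A-A_1|\le C\Lambda^{1/2}\mu_A(r_*\Lambda^{-1/2})\longrightarrow0,\quad\text{as }\Lambda\to\infty .
\end{equation}
Since $r_*\to0$, also $A_1\to I$ uniformly in $B_1$ and $\gamma\to1$ in $C^{1/2}(B_2)$. So Lemma \ref{carl} applies with $\tau=2\s$.

We use it on each component of $\chi W$, where $\chi\in C_0^\infty(B_{3/4})$ and $\chi=1$ in $B_{1/2}$, and add up. Here $f=\chi PW+\gamma A\nabla W\cdot\nabla\chi$ and $F=W\gamma A\nabla\chi$. In the new variables $|PW|\le C\Lambda r_3^2|W|$, so the term $\chi PW$ is absorbed when $C_K$ is large. Caccioppoli's inequality bounds the norms of $\nabla W$ in $B_{\rho/2}$ and $B_{3/4}$ by $C\tau$ times the norms of $W$ in $B_\rho$ and $B_1$. By the choice of $\beta$,
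\[
\max\phi-\phi(\rho_2)\le2\log(4\rho_2/\rho),\qquad\phi(\rho_2)-\phi(\tfrac12)\ge\log\tfrac1{2\rho_2}.
\]
Therefore
\[
m(x,r_2)\le C\left(4\kappa_0^2r_2/r_1\right)^{4\s}m(x,r_1)+C\left(2\kappa_0^2r_2/r_3\right)^{2\s}m(x,r_3).
\]
Because $4\kappa_0^2\le\sqrt\kappa$ and $\s\ge C_K$, the right side is at most
\[
\tfrac12(r_2/r_1)^{7\s}m(x,r_1)+\tfrac12(r_2/r_3)^{\s}m(x,r_3).\qedhere
\]
\end{proof}

After shrinking $\omega$, we may assume that it lies in a cube $Q_0$ with $\overline{Q_0}\subset\Omega$.

\begin{lemma}\label{chain}
One can fix $\e$ so that, for large $\Lambda$, there is $\ell_0\le r_*/\kappa^2$, dividing the side of $Q_0$, with
\[
m(x,\ell_0)\ge\kappa^{-\Lambda^{3/4}},\quad\text{for all }x\in Q_0 .
\]
\end{lemma}

\begin{proof}
Let $r=r_*/2\kappa$. By a covering argument, $m(p,r)\ge cr^{n/2}$ for some $p\in\overline\Omega$. There is $x_0$, with $|x_0-p|\le r$, such that $\Omega\cap B_{2\kappa r}(x_0)$ is star-shaped with respect to every point of $B_{c_1r}(x_0)$, where $c_1=c_1(\Omega)\le1$. Indeed, if $\Omega$ is convex, we contract a fixed interior ball towards $p$. If $\Omega$ is $C^1$ and $p$ is near $\p\Omega$, we write $\Omega$ locally as the region above a graph with small Lipschitz constant and move $p$ up by $r$. Otherwise we take $x_0=p$.

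Since $\Omega$ is Lipschitz, $x_0$ can be joined to any $x\in Q_0$ by a curve of bounded length that stays at distance at least $c_2r$ from $\p\Omega$, with $c_2\le c_1$. Choose $\ell_0$ between $c_2r/2\kappa^2$ and $c_2r/\kappa^2$, dividing the side of $Q_0$. Lemma \ref{three}, with radii $\ell_0$, $2r$, $2\kappa r$ and $\s=\Lambda^{2/3}$, gives $m(x_0,\ell_0)\ge\kappa^{-C\Lambda^{2/3}}$.

Let $x'$ and $x''$ be points of the curve with $|x'-x''|\le\ell_0$. Suppose that $m(x',\ell_0)\ge\kappa^{-\s}$, where $\Lambda^{2/3}\le\s\le\Lambda$. Then
\[
m(x'',\kappa^2\ell_0)\le1\le\kappa^\s m(x'',\kappa\ell_0),
\]
and Lemma \ref{three} gives $m(x'',\ell_0)\ge\kappa^{-8\s}$. We reach $x$ in $C\e\log\Lambda$ steps, with $C$ independent of $\e$. The final exponent is $C\Lambda^{2/3}8^{C\e\log\Lambda}$. It is below $\Lambda^{3/4}$ when $\e$ is small and $\Lambda$ is large.
\end{proof}

Define the doubling index
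\[
\cN(x,r)=\log_\kappa\frac{m(x,\kappa r)}{m(x,r)},
\]
with the value $+\infty$ if $m(x,r)=0$. For a cube $Q$ of side $\ell$, put $\cN(Q)=\sup_{x\in Q}\cN(x,\ell)$. Cubes are half-open.

\begin{lemma}\label{porous}
There are a power $K$ of $\kappa$ and a constant $C_1$ such that the following holds for large $\Lambda$. Let $Q\subset Q_0$ be a cube of side $\ell\le\ell_0$ with $\cN(Q)\le\s$, where $C_1(1+\Lambda\ell^2)^{2/3}\le\s\le\Lambda^{4/5}$. Then
\begin{equation}\label{allsub}
\cN(x,\kappa^{-i}\ell)\le49\s,\quad\text{when }x\in Q,\ 1\le\kappa^i\le K .
\end{equation}
Moreover, if $Q$ is divided into $K^n$ equal cubes, the proportion of them with $\cN>\s/4$ is at most $1/200$.
\end{lemma}

\begin{proof}
The number $K$ chosen below depends only on $n$ and $\kappa$, and $C_1$ is taken large afterwards. We first claim that, for $x\in Q$, $r\le\ell$ and $\s/200\le\s'\le\s$,
\begin{equation}\label{mono}
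\cN(x,r)\le\s'\quad\text{implies}\quad\cN(x,\kappa^{-i}r)\le49\s',\quad\text{when }1\le\kappa^i\le K .
\end{equation}
Lemma \ref{three}, with radii $\kappa^{-i}r$, $r$, $\kappa r$, gives $m(x,r)\le\kappa^{7i\s'}m(x,\kappa^{-i}r)$ for $i\ge1$. This settles $i=1$. For $i\ge2$, use this bound with $i-1$, and apply Lemma \ref{three} again, with radii $\kappa^{-i}r$, $\kappa^{1-i}r$, $r$ and exponent $7\s'$. This proves \eqref{mono} and \eqref{allsub}.

Let $S=\{x\in Q:\cN(x,\ell/K)>\s/4\}$. By \eqref{mono},
\begin{equation}\label{lower}
\cN(x,\kappa^{-i}\ell)>\s/200,\quad\text{when }x\in S,\ 1\le\kappa^i\le K .
\end{equation}
Fix $j\ge3$ with $\kappa^{j-3}>400\cdot49\,(j+2)$. Let $q$ be a $\kappa$-adic subcube of $Q$ of side $R$, and divide it into cubes of side $r=\kappa^{-j}R$, its children. We claim that some child misses $S$, provided that $r\ge\kappa\ell/K$.

Suppose not. Let $q'$ be a child at distance more than $\kappa^2r$ from $\p q$, and let $x\in q'\cap S$. Since $q'\subset B_{\kappa r}(x)$, \eqref{lower} gives $m(x,\kappa^2r)\ge\kappa^{\s/200}\|W\|_{L^2(q')}$. Hence there is a child $q''$, with center within $2\kappa^2r$ of that of $q'$, such that
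\[
\|W\|_{L^2(q'')}\ge\kappa^{\s/400}\|W\|_{L^2(q')} .
\]
Starting from the child $q_0$ that contains the center of $q$, this step can be repeated $\kappa^{j-3}$ times. Let $z$ be the center of $q_0$. With \eqref{allsub}, we get
\[
\kappa^{\kappa^{j-3}\s/400}\|W\|_{L^2(q_0)}\le m(z,\kappa R)\le\kappa^{49(j+2)\s}m(z,r/\kappa).
\]
As $0<m(z,r/\kappa)\le\|W\|_{L^2(q_0)}$, this contradicts the choice of $j$.

Finally, take $K=\kappa^{jJ+1}$, with $(1-\kappa^{-jn})^J\le1/200$, and apply the claim in $J$ successive generations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\ell_i=K^{-i}\ell_0$ and $s_i=C_1(1+\Lambda\ell_i^2)^{2/3}$. Choose $x\in Q_0$ uniformly at random, and let $Q^i$ be the cube of side $\ell_i$ in the subdivision of $Q_0$ that contains $x$. Put $\s_0=\Lambda^{3/4}$. As long as $\s_i\le\Lambda^{4/5}$, define
\[
\s_{i+1}=\begin{cases}s_{i+1}+\s_i/4,&\text{if }\cN(Q^{i+1})\le\s_i/4,\\ s_{i+1}+49\s_i,&\text{otherwise}.\end{cases}
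\]
If some $\s_i$ exceeds $\Lambda^{4/5}$, we stop and set the later terms equal to zero. By Lemmas \ref{chain} and \ref{porous}, $\cN(Q^i)\le\s_i$ until we stop, and the expectations satisfy
\[
\mathbb E\,\s_{i+1}\le\tfrac12\mathbb E\,\s_i+s_{i+1}.
\]
Since $s_i\le C(1+4^{-i}\Lambda^{2/3})$, it follows that $\mathbb E\,\s_i\le C(1+2^{-i}\Lambda^{3/4})$.

Let $i_*=\lceil\log_2\Lambda\rceil$ and $\ell=\ell_{i_*}$. By Chebyshev's inequality, the probability of having stopped by step $i_*$ is $O(\Lambda^{-1/20})$. Also, $\mathbb E\,\s_{i_*}\le C$. So there is $C_2=C_2(\omega)$ such that, for large $\Lambda$, all $x\in Q_0$ outside a set of measure $|\omega|/2$ satisfy
\begin{equation}\label{good}
\cN(x,\ell)\le C_2,\qquad m(x,\ell)\ge K^{-49i_*\Lambda^{4/5}}m(x,\ell_0)\ge2e^{-\Lambda^{5/6}} .
\end{equation}
The second bound comes from \eqref{allsub} and Lemma \ref{chain}.

Let $\eta>0$. Since $\ell\to0$, the Lebesgue density theorem gives, for large $\Lambda$, a point $x\in\omega$ with \eqref{good} and $|B_\ell(x)\setminus\omega|\le\eta|B_\ell|$. As $\Lambda\ell^2\le1$, the inequalities of H\"older, Sobolev and Caccioppoli yield
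\[
\|W\|_{L^2(B_\ell(x)\setminus\omega)}\le C\eta^{1/2n}m(x,\kappa\ell)\le C\eta^{1/2n}\kappa^{C_2}m(x,\ell).
\]
Fix $\eta$ so that the right side is at most $\frac12m(x,\ell)$. Then $\|W\|_{L^2(\omega)}\ge e^{-\Lambda^{5/6}}$.
\end{proof}

We turn to the heat equation, and write $\D^x=\{t:(x,t)\in\D\}$.

\begin{theorem}\label{T5}
There is an absolute constant $c_0>0$ with the following property. For each $\omega\subset\Omega$ of positive measure there is $\delta_0>0$ such that the solutions of \eqref{heat} satisfy
\begin{equation}\label{tele}
e^{-\delta^{-6}}\|u(t_2)\|-e^{-(1+c_0)\delta^{-6}}\|u(t_1)\|\le\int_{\D\cap(\Omega\times(t_1,t_2))}|u|\,dxdt,
\end{equation}
when $0\le t_1<t_2\le T$, $\delta=t_2-t_1\le\delta_0$, and $|\D^x\cap(t_1,t_2)|\ge\frac78\delta$ for all $x\in\omega$.
\end{theorem}

\begin{proof}
We use a standard consequence of the two-constants theorem. There are absolute constants $C$ and $\theta\in(0,\frac14]$ such that
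\begin{equation}\label{two}
\sup_{|z|\le1}|g(z)|\le C\Big(\int_F|g|\Big)^\theta M^{1-\theta},
\end{equation}
when $g$ is holomorphic and bounded by $M$ in $|z|<4$, and $F\subset[-1,1]$ has measure at least $1$.

Call $I$ the right side of \eqref{tele}. Set $t_0=(t_1+t_2)/2$, $\lambda=\delta^{-7}$, $\eta=e^{-\lambda\delta/4}$ and $v=\mathcal E_\lambda u$. The function $v$ is entire in $t$. Nash's bound $\|e^{tP}\|_{L^2\to L^\infty}\le Ct^{-n/4}$ shows that
\[
|v(x,z)|\le M:=C\lambda^{n/4}\|u(t_1)\|,\quad\text{when }\operatorname{Re}z\ge t_1 .
\]
Also, $\|u(t)-v(t)\|\le\eta\|u(t_1)\|$ for $t\ge t_1+\delta/4$.

Define $W=(W_j)_{j\ge0}$ by $W_j=(2\lambda)^{-j}\p_t^jv(\cdot,t_0)$. Then $PW_j=2\lambda W_{j+1}$ and $\|W_j\|\le2^{-j}\|u(t_1)\|$. So Theorem \ref{T4} applies with $\Lambda=2\lambda$. For $j\le\lambda\delta/8$, Cauchy's estimate gives
\[
|W_j(x)|\le2^{-j}\sup_{|z-t_0|\le\delta/8}|v(x,z)| .
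\]
The remaining components have total norm at most $2\eta^\theta\|u(t_1)\|$. For $x\in\omega$, apply \eqref{two} to $g(z)=v(x,t_0+\delta z/8)$, with the set $F$ that corresponds to $\D^x$. Integration over $\omega$ and H\"older's inequality give
\[
\begin{split}
\|W\|_{L^2(\omega)}&\le C\left(\delta^{-1}I+\eta\|u(t_1)\|\right)^\theta M^{1-\theta}+2\eta^\theta\|u(t_1)\|\\
&\le C\lambda^{n/4}\left(\eta^{\theta-1}\delta^{-1}I+\eta^\theta\|u(t_1)\|\right).
\end{split}
\]
On the other hand,
\[
\|u(t_2)\|\le\|v(t_0)\|+\eta\|u(t_1)\|\le e^{(2\lambda)^{5/6}}\|W\|_{L^2(\omega)}+\eta\|u(t_1)\| .
\]
Since $\lambda\delta=\delta^{-6}$ and $\lambda^{5/6}=o(\delta^{-6})$, \eqref{tele} follows with $c_0=\theta/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For almost every $(x,l)\in\D$, $l$ is a density point of $\D^x$. By the theorems of Fubini and Egorov, there are $l\in(0,T)$ and $\omega\subset\Omega$ of positive measure such that $|\D^x\cap(l,l+t)|/t\to1$ as $t\to0^+$, uniformly for $x\in\omega$.

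Let $z=(1+c_0)^{1/6}$, $l_m=l+z^{-m}$ and $\delta_m=l_m-l_{m+1}$. There is $m_0$ such that $l_{m_0}<T$ and Theorem \ref{T5} applies to $(l_{m+1},l_m)$ for all $m\ge m_0$. Since $(1+c_0)\delta_m^{-6}=\delta_{m+1}^{-6}$, the left sides of \eqref{tele} telescope, and
\[
e^{-\delta_{m_0}^{-6}}\|u(T)\|\le e^{-\delta_{m_0}^{-6}}\|u(l_{m_0})\|\le\int_\D|u|\,dxdt .\qedhere
\]
\end{proof}

\begin{remark}\label{R1}
{\it Suppose only that $\mu_A(r)=O(r\log\frac1r)$. Then the quantity in \eqref{moll} is $O(1/\e)$, so Lemma \ref{three} holds with $K=\kappa^2$ for a large fixed $\e$. Let $W$ be a normalized eigenfunction with $W(x_0)\ne0$, and put $\ell_0=r_*/\kappa^2$. Then $m(x_0,\ell_0)\ge\kappa^{-\Lambda^{2/3}}$ for all large $\Lambda$. Along a segment $[x_0,x]\subset\Omega$ of length $d$, the iteration in Lemma \ref{chain} multiplies the exponent by at most $8\Lambda^{Cd}$. If $Cd<\frac14$, we get $m(x,\ell_0)>0$ for all large $\Lambda$, so $x$ is in the support of $W$. By connectedness, no eigenfunction vanishes on an open set. This fact is also covered by \cite{J}.}
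\end{remark}

\section{Anisotropic conductivities}\label{S3}

In this section $(y,s)\in\T^2\times\R$, $B$ is a real symmetric $2\times2$ matrix, and we construct solutions of
\begin{equation}\label{cyl}
\p_s^2u+\nabla_y\cdot(B\nabla_yu)+\lambda u=0 .
\end{equation}
For constant $B$ and $k\in\Z^2$, the function $e^{-qs}\cos(k\cdot y)$ is a solution when $q^2=Bk\cdot k-\lambda$. Two vectors are called \emph{transversal} when the lines they span make an angle of at least $\pi/10$. The first lemma exchanges two such solutions.

\begin{lemma}\label{switch}
There are absolute constants $c,C>0$ with the following property. Let $B$ be constant, with $|B-I|\le\frac1{10}$. Let $k,k'\in\Z^2$ be transversal, and suppose that
\[
Bk'\cdot k'=(1-\delta)Bk\cdot k,\quad0\le\lambda\le\tfrac45Bk'\cdot k',\quad0<\delta\le c,\quad\delta h|k|\ge C .
\]
Let $q,q'>0$ be the decay rates of $k$ and $k'$, and let $e$ be a unit vector orthogonal to $k'-k$. Then there is a smooth real function $b$, supported where $\big||s|-h/4\big|\le3/|k|$, with
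\[
|b|+|\nabla b|\le C|k|e^{-c\delta h|k|},
\]
such that \eqref{cyl}, with the matrix $B+b\,e\otimes e$, has a smooth real solution equal to $e^{-qs}\cos(k\cdot y)$ for $s\le-h/3$ and to $e^{-q's}\cos(k'\cdot y)$ for $s\ge h/3$.
\end{lemma}

\begin{proof}
Let $m=k'-k$ and $\vartheta=m\cdot y$, and let $\mathcal L$ be the operator in \eqref{cyl} with the constant matrix $B$. By transversality, $|m|$ and $|k\cdot e|$ are comparable to $|k|$. The identities
\[
2Bk\cdot m=-\delta Bk\cdot k-Bm\cdot m,\qquad2Bk'\cdot m=-\delta Bk\cdot k+Bm\cdot m
\]
show that $|Bk\cdot m|$ and $|Bk'\cdot m|$ are comparable to $|k|^2$. Also, $q-q'$ is comparable to $\delta|k|$.

Put $U_0=e^{ik\cdot y-qs}$ and $\e(s)=e^{(q-q')s}$. Then $U_1=U_0(1+\e e^{i\vartheta})$ is the sum of the two complex modes, so $\mathcal LU_1=0$. We connect $U_0$ to $U_1$ in the region $|s+h/4|\le3/|k|$, where $\e\le\e_0:=Ce^{-c\delta h|k|}$. We look for
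\[
U=U_0\exp\left(\tfrac12g+i\psi\right),
\]
with real functions $g$ and $\psi$ of $(\vartheta,s)$. If $b$ depends only on $(\vartheta,s)$, then
\[
\nabla_y\cdot\left(b\,(e\otimes e)\nabla_yU\right)=-b\,(k\cdot e)^2U .
\]
So we may take $b=(k\cdot e)^{-2}\mathcal LU/U$, provided that this is real. That condition reads
\begin{equation}\label{transport}
(Bk\cdot m+Bm\cdot m\,\psi_\vartheta)\,g_\vartheta+\psi_sg_s=2q\psi_s-\psi_{ss}-Bm\cdot m\,\psi_{\vartheta\vartheta}.
\end{equation}

Let $\chi(s)$ be a standard cutoff that rises from $0$ to $1$ in $|s+h/4|\le1/|k|$. Set $\psi=\chi\arg(1+\e e^{i\vartheta})$, and solve \eqref{transport} by characteristics, with $g(0,s)=2\chi\log(1+\e)$. We use $\vartheta$ as the parameter. Since $\psi$ is odd in $\vartheta$, the right sides of the equations for $ds/d\vartheta$ and $dg/d\vartheta$ are odd and $2\pi$-periodic in $\vartheta$. Their solutions are therefore even, agree at $\vartheta=\pm\pi$, and are periodic. So $g$ is $2\pi$-periodic.

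Along a characteristic, $s$ varies by $O(\e_0/|k|)$. By uniqueness, $U=U_0$ for $s+h/4\le-2/|k|$ and $U=U_1$ for $s+h/4\ge2/|k|$. In the variables $(\vartheta,|k|s)$, the functions $\psi$ and $g$ are $O(\e_0)$ in every $C^l$ norm. This gives the bound for $b$.

Near $s=h/4$ the second mode dominates, and the same construction connects $U_1$ to $e^{ik'\cdot y-q's}$. Finally, take real parts.
\end{proof}

The perturbation $b\,e\otimes e$ annihilates $k'-k$. So it does not affect the modes whose frequency is parallel to $k'-k$. This motivates the next definition. Fix a smooth even function $b_0(s)$, with $\frac12\le b_0\le1$, $b_0=\frac12$ near $0$ and $b_0=1$ for $|s|\ge\frac12$.

\begin{definition}
A smooth matrix $B(y,s)$, even in $s$, is \emph{admissible} when the following hold.
\begin{itemize}
\item[(a)] $B-b_0I$ has compact support in $\{1<|s|<2\}$, and $|B-b_0I|<\frac1{100}$.
\item[(b)] There are finitely many disjoint closed intervals $J_i\subset(1,2)$, of total length less than $\frac12$, such that $B$ is independent of $y$ for $|s|\notin\bigcup J_i$.
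\item[(c)] For each $i$ there is $m_i\in\Z^2\setminus\{0\}$ such that $Bm_i$ is independent of $y$ for $|s|\in J_i$.
\end{itemize}
\end{definition}

\begin{lemma}\label{stage}
There is an absolute constant $C$ with the following property. Let $B$ be admissible. Suppose that $\delta$ and $h/\delta$ are small enough, depending on $B$, and let $N=\lceil h^{-4}\rceil$. Then there is an admissible $B'$, with
\[
|B'-B|\le C\delta,\qquad|\nabla(B'-B)|\le C\delta/h,
\]
such that \eqref{cyl}, with the matrix $B'$ and some $\lambda\in[N^2/2,N^2]$, has a smooth solution $u$ with $\|u\|_{L^2(\{|s|<1\})}\ge1$ and
\begin{equation}\label{tail}
u=a\,e^{-q(|s|-2)}\cos(k\cdot y)\ \text{ for }|s|\ge2,\qquad0<a\le1,\quad q\ge Ne^{\delta/30h}.
\end{equation}
\end{lemma}

\begin{proof}
We work in $s\ge0$ and extend by evenness. Constants that depend on $B$ are written $C_B$ and $c_B$.

\emph{The starting mode.} For large $N$, the bottom $\lambda$ of the spectrum of $-\p_s^2+N^2b_0$ on $\R$ lies in $[\frac12N^2,\frac34N^2]$. It is an eigenvalue with an even positive eigenfunction $w$, which is a decaying exponential for $s\ge\frac12$. Normalize $w(1)=1$. For $s\le1$ we take $u=w(s)\cos(k_0\cdot y)$, with $k_0=(N,0)$.

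\emph{Cells and directions.} In each component of $(1,2)\setminus\bigcup J_i$, pack as many disjoint open intervals of length $3h$ as possible. We call them cells, and denote their centers by $s_1<\dots<s_M$. Each component has at least two cells, and $M\ge1/7h$. Put $s_0=1$ and $s_{M+1}=2$.

Choose $d_0,\dots,d_M$ in $\Z^2$ as follows. Take $d_0=(1,0)$, and $d_j=m_i$ when $J_i\subset(s_j,s_{j+1})$. No two of these indices are consecutive. Choose the other $d_j$ among $(1,0)$, $(0,1)$ and $(1,\pm1)$, so that consecutive vectors are transversal. This is possible because a line fails to be transversal to at most one of these four vectors.

\emph{Frequencies.} Choose inductively an integer multiple $k_j$ of $d_j$ with
\[
1+\delta\le\frac{B(s_j)k_j\cdot k_j}{B(s_j)k_{j-1}\cdot k_{j-1}}\le1+2\delta .
\]
Let $k(s)=k_j$ on $[s_j,s_{j+1})$. By (b) and (c), $Bk(s)$ is independent of $y$. The logarithm of $Q(s)=Bk(s)\cdot k(s)$ jumps up by at least $\delta/2$ at $s_1,\dots,s_M$, and elsewhere its derivative is bounded by $C_B$. At least $c_B/h$ jumps occur in an initial interval where $B=I$. Hence, when $\delta/h$ is large,
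\begin{equation}\label{growth}
Q\ge N^2\ \text{ in }[1,2),\qquad|k_M|^2\ge N^2e^{\delta/14h-C_B}.
\end{equation}
The first bound also justifies the inductive choice: successive multiples of $d_j$ change the quotient by at most $C_B/N\le\delta$.

\emph{The matrix.} By transversality, we can subtract from $B(s_j)$ a symmetric matrix of rank one and size $O(\delta)$, which annihilates $k_{j-1}$, to obtain a matrix $B_j$ with
\[
B_jk_j\cdot k_j=(1-\delta)B_jk_{j-1}\cdot k_{j-1}.
\]
In the $j$-th cell, replace $B$ by $(1-\chi)B+\chi B_j$, where $\chi(s)$ is a standard cutoff supported in the cell and equal to $1$ on its middle third. The resulting matrix $\widetilde B$ satisfies $|\p_s^l(\widetilde B-B)|\le C\delta h^{-l}$ for $l\le2$. Define
\[
q(s)=\big(\widetilde Bk(s)\cdot k(s)-\lambda\big)^{1/2},
\]
which is comparable to $|k(s)|$. Outside the middle thirds, set
\[
u=\exp\Big(-\int_1^sq\Big)\cos(k(s)\cdot y),\qquad B'=\widetilde B-\frac{\p_sq}{|k(s)|^2}\,I .
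\]
Then \eqref{cyl} holds there exactly, including on the intervals $J_i$. The last term in $B'$ is $O(\delta/hN)$, its derivative is $O(\delta/h^2N)$, and it vanishes where $\widetilde B$ is locally constant.

On the middle third of the $j$-th cell we use Lemma \ref{switch}, centered at $s_j$, to pass from $k_{j-1}$ to $k_j$. Since $\delta h\ge h^2\ge N^{-1/2}$ and $|k_j|\ge N/2$, the function $b$ is smaller than $h$ in $C^1$. Its support adds two intervals to the family $\{J_i\}$, each with the vector $k_j-k_{j-1}$. The total added length is $O(h^3)$. Thus $B'$ is admissible and has the stated bounds.

For $s\ge2$, $u$ is the mode $k_M$, with decay rate $q\ge|k_M|/2$. So \eqref{tail} follows from \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Embed $\T^{n-1}$ in $\mathcal O$ as a smooth hypersurface. After a change of the normal variable in a tubular neighborhood, we get an embedding $\Psi:\T^{n-1}\times[-3,3]\to\mathcal O$ with constant Jacobian. To an admissible $B$ we associate the matrix $A$ given by
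\[
A\circ\Psi=D\Psi\,\operatorname{diag}(B,I_{n-2})\,D\Psi^{t},\quad\text{for }|s|\le\tfrac52 .
\]
We continue it in a fixed smooth way, so that it is elliptic and equals $I$ outside the image of $\Psi$. Solutions of \eqref{cyl}, taken independent of the other $n-3$ angles, then solve $\nabla\cdot(A\nabla u)+\lambda u=0$ in $|s|<\frac52$.

Start from $b_0I$ and apply Lemma \ref{stage} repeatedly, with $h=h_j\to0$ and $\delta=\delta_j=L\mu(h_j)$. Here $L\ge1$ is fixed. This is allowed because $\mu(r)/r\to\infty$. We obtain $A_j$, $N_j$, $\lambda_j$, $u_j$ and $q_j$. Let $f_j=\chi(s)u_j$, where $\chi\in C_0^\infty(-\frac52,\frac52)$ equals $1$ on $[-\frac94,\frac94]$. We let $h_j$ decrease so fast that
\[
\delta_{j+1}\le\tfrac12\delta_j,\qquad\frac{\delta_{j+1}}{h_{j+1}}\ge2\,\frac{\delta_j}{h_j},\qquad\delta_{j+1}\|\nabla f_j\|\le e^{-q_j}.
\]
The $A_j$ converge uniformly to a uniformly elliptic matrix $A$. Since $\mu(r)$ increases and $\mu(r)/r$ does not,
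\[
\mu_A(r)\le Cr+Cr\sum_{h_j\ge r}\frac{\delta_j}{h_j}+C\sum_{h_j<r}\delta_j\le CL\mu(r),\quad\text{for }r\le1 .
\]

The function $f_j$ is supported in $\mathcal O$, and $\|f_j\|\ge c$. By \eqref{tail}, for large $j$,
\begin{equation}\label{quasi}
\|(P+\lambda_j)f_j\|_{H^{-1}(\Omega)}\le Cq_je^{-q_j/4}+\|A-A_j\|_\infty\|\nabla f_j\|\le e^{-q_j/5}.
\end{equation}
By the spectral theorem, $\|f_j-\mathcal E_{2\lambda_j}f_j\|\le Ce^{-q_j/5}$. So $\mathcal E_{2\lambda_j}f_j$ has norm at least $c/2$ in $\Omega$, and at most $Ce^{-q_j/5}$ in $\Omega\setminus\mathcal O$. Since $q_j/\sqrt{\lambda_j}\to\infty$, \eqref{LR} fails.

Under \eqref{big}, choose the $h_j$ with $\mu(h_j)\ge c_1h_j\log\frac1{h_j}$, and take $L\ge300/c_1$. Then $q_j\ge N_jh_j^{-10}\ge\lambda_j^{3/2}$. Let $u$ solve \eqref{heat} with $u_0=f_j$. The energy inequality and \eqref{quasi} give
\[
\|u(t)-e^{-\lambda_jt}f_j\|\le C\sqrt T\,e^{-\lambda_j^{3/2}/5},\quad\text{for }0\le t\le T .
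\]
The right side bounds $\|u(t)\|_{L^2(\Omega\setminus\mathcal O)}$, while $\|u(T)\|\ge\frac c2e^{-\lambda_jT}$ for large $j$. This proves \eqref{fail}.
\end{proof}

\section{Isotropic conductivities}\label{S4}

We work again on $\T^2\times\R$, now with a scalar $\gamma$ and the operator
\[
\cP u=\nabla\cdot(\gamma\nabla u)+u-(n-3)\gamma u .
\]
A function is called odd, or even, when it is so in each of $y_1$ and $y_2$. For a large integer $N$, put
\[
N'=N+\lceil N^{1/2}\log^2N\rceil,\quad\delta=\frac{N'-N}N,\quad h=N^{-1/2},\quad q_N=(N^2+n-3)^{1/2}.
\]
Fix $\chi\in C_0^\infty(-3,3)$, with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$. In the next two lemmas,
\begin{equation}\label{gam}
\gamma=\exp\big(3\delta\,\chi(s/h)\cos2Ny_1\big),\qquad|s|\le4h .
\end{equation}
This oscillation is resonant with $\sin Ny_1$, and makes that mode decay faster than the mode of higher frequency $\sin N'y_2$. The precise statement is a WKB expansion, proved in Section \ref{S6}.

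\begin{lemma}\label{wkb}
Let $J\ge1$. For large $N$ and $i=1,2$, there are smooth real functions $p_i(s)$ and $G_i(y_1,s)$, with $G_i$ even, such that the functions
\[
E_i=e^{-\int_0^sp_i},\quad u_1=E_1G_1\sin Ny_1\sin y_2,\quad u_2=E_2G_2\sin y_1\sin N'y_2
\]
have the following properties.
\begin{itemize}
\item[(a)] $G_i=1+O(\delta)$ and $p_i=N(1+O(\delta))$. For $|s|\le2h$, $p_1-p_2\ge\delta N/3$.
\item[(b)] For all $l\ge0$, $\|G_i\|_{C^l}+\|p_i\|_{C^l}\le C_{l,J}N^{l+1}$ and $\|E_i^{-1}\cP u_i\|_{C^l}\le C_{l,J}N^{l-J}$.
\item[(c)] $\cP u_i=0$ for $|s|\le2h$ and for $|s|\ge3h$. For $|s|\ge3h$, $G_i$ is locally constant, $p_1=q_N$ and $p_2=q_{N'}$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{cell}
For large $N$ there is a smooth, real, odd function $u$ on $\T^2\times[-4h,4h]$, with $|\cP u|\le N^{-4}|u|$ and $|u|+|\nabla u|\le N^{C}$, such that
\[
u=\begin{cases}e^{-q_N(s+4h)}\sin Ny_1\sin y_2,&\text{for }s\le-3h,\\ a\,e^{-q_{N'}(s-4h)}\sin y_1\sin N'y_2,&\text{for }s\ge3h,\end{cases}
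\]
where $0<a\le e^{-\sqrt N}$.
\end{lemma}

\begin{proof}
Below, the exponents $C$ do not depend on $J$, and $N$ is large in terms of $J$. Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
v=\zeta(s/h)\,u_1+\zeta(-s/h)\,u_2 .
\]
Then $\cP v=0$ for $|s|\le h$ and for $|s|\ge3h$. Elsewhere $\cP v$ is very small, but it need not vanish on the nodal set of $v$. We correct this in the region $s\le-h/2$. The region $s\ge h/2$ is treated in the same way, with the two modes exchanged.

Let $S=E_1\sin y_1\sin y_2$, $w=v/S$ and $\widetilde\cP g=S^{-1}\cP(Sg)$. Division of an odd function by $\sin y_1\sin y_2$ costs two derivatives. So $\widetilde\cP$ preserves smooth even functions, and $|\widetilde\cP g|\le N^C\|g\|_{C^4}$ for such $g$.

In our region, the second term of $v$ is supported in $s\ge-2h$. There, by (a),
\[
E_2/E_1\le e^{-\delta Nh/6}\le e^{-\frac16\log^2N}.
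\]
Hence $w=G_1D$, with $D=\sin Ny_1/\sin y_1$, up to an error whose derivatives are smaller than any power of $1/N$. The identity $D\sin y_1=\sin Ny_1$ shows that $|D|+|D'|\ge\frac12$. With $f=\widetilde\cP w$, we conclude that
\[
\|w\|_{C^5}\le N^C,\qquad w^2+|\nabla w|^2\ge N^{-C},\qquad\|f\|_{C^4}\le N^{C-J}.
\]

Define the even function
\[
c=-\frac f{2\gamma\,(w^2+|\nabla w|^2)},\qquad\|c\|_{C^4}\le N^{C-J}.
\]
The product rule gives $\widetilde\cP(cw^2)=2\gamma c|\nabla w|^2+wR$, where
\[
R=cf+\widetilde\cP(cw)-cw\,\widetilde\cP1+2\gamma\nabla c\cdot\nabla w=O(N^{C-J}).
\]
Therefore $\widetilde\cP(w+cw^2)=w(R-2\gamma cw)$. For a large fixed $J$, the function $u=v(1+cw)$ satisfies $|\cP u|\le N^{-4}|u|$. It equals $v$ wherever $\cP v=0$.

Finally, multiply $u$ by a constant to normalize it at $s=-4h$. The bounds for $a$, $u$ and $\nabla u$ follow from (a) and (b), since $Nh=\sqrt N$.
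\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1: a solution with a small potential.} Let $N=N_0$ be large, and put $N_{j+1}=N_j'$. Starting at $s=\frac12$, place end to end the cells of Lemma \ref{cell} for $N_0,N_1,\dots$. We exchange $y_1$ and $y_2$ in every second cell, and multiply the solutions by constants so that they match. The total length is
\[
8\sum_jN_j^{-1/2}\le C\sum_j\frac{N_{j+1}-N_j}{N_j\log^2N_j}\le\frac C{\log N}.
\]
So the cells accumulate at some $s_*<\frac34$. For $s\ge s_*$, set $u=0$ and $\gamma=1$.

In the $j$-th cell, $|u|+|\nabla u|\le N_j^Ce^{-\sqrt{N_{j-1}}}$. Thus $u$ is $C^1$. By \eqref{gam}, in that cell
\[
|\gamma-1|+N_j^{-1}|\nabla\gamma|\le CN_j^{-1/2}\log^2N_j,
\]
and $\gamma=1$ near its ends. Hence $\gamma$ has modulus of continuity $Cr^{1/2}\log^2\frac1r$.

For $s\le\frac12$, let $\gamma=\gamma_0(s)$ be smooth and nondecreasing, equal to $1$ for $s\ge0$ and to $(2N)^{-2}$ for $s\le-1/N$. Continue $u=w(s)\sin Ny_1\sin y_2$ as an exact solution of $\cP u=0$. For $s\le-1/N$, this means $w''+(3N^2-n+2)w=0$. So $w(-d)=0$ for some $d\in[1/N,4/N]$. Set
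\[
\Omega=(0,\pi)^{n-1}\times(-d,1),\qquad U=u\,\sin y_3\cdots\sin y_{n-1}.
\]
Then $U$ vanishes on $\p\Omega$ and for $s\ge s_*$, and in the weak sense
\begin{equation}\label{pot}
\nabla\cdot(\gamma\nabla U)+U=VU .
\end{equation}
Here $V$ is a function on $\T^2\times\R$, supported in $\frac12\le s\le s_*$, and $|V|\le N^{-4}$.

\emph{Step 2: removal of the potential.} Suppose that $\psi\in C^1(\T^2\times[-d,1])$ is positive and
\begin{equation}\label{psi}
\nabla\cdot(\gamma\nabla\psi)+\psi-\psi^{-1}=V\psi .
\end{equation}
Then \eqref{pot} gives
\[
\nabla\cdot\big(\gamma\psi^2\nabla(U/\psi)\big)=\psi\,\nabla\cdot(\gamma\nabla U)-U\,\nabla\cdot(\gamma\nabla\psi)=-U/\psi .
\]
So $U/\psi$ is a Dirichlet eigenfunction for the conductivity $\gamma\psi^2$, and it vanishes for $s\ge s_*$. This conductivity has the required modulus, and extends to $\Rn$ by reflections. It remains to find $\psi=1+g$. Equation \eqref{psi} becomes
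\begin{equation}\label{g}
\nabla\cdot(\gamma\nabla g)+2g=V(1+g)+\frac{g^2}{1+g}.
\end{equation}

\emph{Step 3: the region $0\le s\le1$.} There $\gamma$ is uniformly close to $1$. Since $\pi^2>2$, the Dirichlet problem for the operator on the left of \eqref{g} is coercive in $\T^2\times(0,1)$. By Moser's estimate, its inverse is bounded on $L^\infty$, uniformly in $N$. The contraction principle gives a solution with $g=0$ at $s=0,1$ and $|g|\le CN^{-4}$. By Schauder's estimates, $g$ is $C^1$.

For $0\le s<\frac12$, \eqref{g} is the analytic equation $\Delta g+2g=g^2/(1+g)$. Let $g_1=\p_sg(\cdot,0)$. Then $|g_1|\le CN^{-4}$. By the analyticity estimates up to the boundary \cite[Chapter 6]{Mo}, $|\widehat g_1(k)|\le Ce^{-3r|k|}$, with $C$ and $r>0$ independent of $N$. Taking the geometric mean of the two bounds,
\[
\|g_1\|_r\le CN^{-2},\qquad\text{where}\quad\|f\|_r=\sum_{k\in\Z^2}|\widehat f(k)|e^{r|k|}.
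\]
Each $\|\cdot\|_r$ is a Banach algebra norm.

\emph{Step 4: the region $-d\le s\le0$.} We solve the Cauchy problem for \eqref{g} with data $(0,g_1)$ at $s=0$. For $s\le s'$, let $\Gamma_k(s,s')$ be the solution of
\[
(\gamma_0v')'+(2-|k|^2\gamma_0)v=0,\qquad v(s')=0,\quad\gamma_0v'(s')=1 .
\]
The function $X=(|k|+N)|v|+|v'|$ satisfies $|X'|\le(|k|+8N+\gamma_0'/\gamma_0)X$. Since $d\le4/N$, Gronwall's lemma gives
\[
|\Gamma_k(s,s')|\le CNe^{|k|(s'-s)},\quad\text{for }-d\le s\le s'\le0 .
\]
The Cauchy problem is equivalent to
\[
\widehat g(k,s)=\Gamma_k(s,0)\,\widehat g_1(k)+\int_0^s\Gamma_k(s,s')\Big(\frac{g^2}{1+g}\Big)^{\!\wedge}(k,s')\,ds' .
\]
We use the norm $\|g\|_*=\sup_s\|g(\cdot,s)\|_{r-|s|}$, and may assume that $d\le r/2$. The first term on the right has norm $O(1/N)$. On a ball $\|g\|_*\le\eta\le\frac12$, the second has norm $O(\eta^2)$ and Lipschitz constant $O(\eta)$. So there is a solution with $\|g\|_*=O(1/N)$. It is real and smooth, and its Cauchy data agree with those of Step 3. Hence $\psi=1+g$ is a positive $C^1$ solution of \eqref{psi}.
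\end{proof}

\begin{remark}\label{R2}
{\it Let $\gamma$ and $e$ be the conductivity and the eigenfunction just constructed. In a small ball centered on $\{s=s_*\}$, the equation $\nabla\cdot(\gamma\nabla\psi_1)+\psi_1=0$ has a positive $C^1$ solution. Then $v=e/\psi_1$ solves $\nabla\cdot(\gamma\psi_1^2\nabla v)=0$. It vanishes on half of the ball and is not identically zero. Thus unique continuation fails for a scalar conductivity that belongs to $C^\alpha$ for all $\alpha<\frac12$.}
\end{remark}

\section{Applications}\label{S5}

We now consider the controlled equation
\begin{equation}\label{control}
\begin{cases}
\p_ty-\nabla\cdot(\gamma A\nabla y)=\chi_\D v,&\text{in }\Omega\times(0,T),\\
y=0,&\text{on }\p\Omega\times(0,T),\\
y(0)=y_0,&\text{in }\Omega.
\end{cases}
\end{equation}
The first two corollaries are deduced in the standard way; compare \cite[Section 5]{AEWZ}.

\begin{corollary}\label{C2}
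Under the hypotheses of Theorem \ref{T1}, for each $y_0\in L^2(\Omega)$ there is a control $v$, with $\|v\|_{L^\infty(\D)}\le C\|y_0\|$, such that $y(T)=0$.
\end{corollary}

\begin{proof}
Let $\varphi(t)=e^{(T-t)P}\varphi_T$, with $\varphi_T\in L^2(\Omega)$. Theorem \ref{T1}, applied to the reflection of $\D$ in time, gives
\[
\Big|\int_\Omega y_0\,\varphi(0)\,dx\Big|\le C\|y_0\|\,\|\varphi\|_{L^1(\D)} .
\]
By the Hahn-Banach theorem there is $v$, with the stated bound, such that $\int_\D v\varphi=-\int_\Omega y_0\varphi(0)$ for all $\varphi_T$. This identity means that $y(T)=0$.
\end{proof}

Next, fix $M>0$, $y_0\ne0$ and a set $\omega\subset\Omega$ of positive measure. A \emph{minimal time control} is a control with $|v|\le M$, acting in $\omega$, which drives $y_0$ to zero in the least possible time $T^*$.

\begin{corollary}\label{C3}
Under the hypotheses of Theorem \ref{T1}, every minimal time control satisfies $|v|=M$ almost everywhere in $\omega\times(0,T^*)$. Hence there is at most one.
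\end{corollary}

\begin{proof}
Suppose that $|v|\le M-\e$ on a set $\D\subset\omega\times(t_0,T^*)$ of positive measure, with $t_0>0$. Let $y$ be the corresponding trajectory, and let $0<\tau<t_0$. Start from $y_0-y(\tau)$ at time $\tau$, and evolve freely until $t_0$. By Corollary \ref{C2}, the resulting state can be driven to zero at time $T^*$ by a control $v'$ supported in $\D$, with $|v'|\le C\|y_0-y(\tau)\|$. Here $C$ does not depend on $\tau$.

For small $\tau$, $|v+v'|\le M$. This control takes $y_0$ at time $\tau$ to zero at time $T^*$, which contradicts the minimality of $T^*$. Uniqueness follows because the average of two minimal time controls is again one.
\end{proof}

Beyond the thresholds, controllability is lost in two different ways.

\begin{corollary}\label{C4}
Let $n\ge3$, and consider controls in $L^2$.
\begin{itemize}
\item[(i)] For each ball $\mathcal O\subset\Omega$ there is a log-Lipschitz matrix $A$, equal to $I$ outside $\mathcal O$, with the following property. For every $T>0$, equation \eqref{control} with $\gamma=1$ is approximately controllable from every nonempty open subset of $\Omega$, but it is not null controllable from $\Omega\setminus\mathcal O$.
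\item[(ii)] With $\Omega$, $\gamma$ and $\omega$ as in Theorem \ref{T3}, equation \eqref{control} is neither approximately nor null controllable from $\omega$, in any time.
\end{itemize}
\end{corollary}

\begin{proof}
By duality and analyticity in time, approximate controllability from an open set holds if and only if no eigenfunction vanishes on it. Null controllability is equivalent to \eqref{obs} with the norm of $L^2(\D)$ on the right. So (i) follows from Remark \ref{R1} and \eqref{fail}, and (ii) follows from Theorem \ref{T3}.
\end{proof}

\section{Appendix}\label{S6}

\begin{proof}[Proof of Lemma \ref{carl}]
We may assume that $w\in C_0^\infty(U)$, since approximating $w$ in $H_0^1(U)$ changes $F$ by a term that tends to zero in $L^2$. The set $U$ has the form $\{|x|<R(x/|x|)\}$, where $R$ is Lipschitz, with a constant that depends on $K$. Mollifying $R$ and contracting slightly, we may replace $U$ by a smooth subdomain that contains $\overline{B_{\rho/2}}$ and the support of $w$, and whose exterior normal satisfies $x\cdot\nu\ge c(n,K)$.

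\emph{Step 1: $\gamma=1$, $A=A_1$ and $F=0$.} In this step we allow any $w\in H^2(U)\cap H_0^1(U)$. Put $v=e^{\tau\phi}w$, $X=A\nabla\phi$ and $p=X\cdot\nabla\phi$. Let $b$ be smooth, with $b=\Delta\phi+(2+\beta)|x|^{-\beta-2}$ outside $B_{\rho/2}$. Then
\[
e^{\tau\phi}f=S+\tau R+O(\tau|v|),
\]
where $S=\nabla\cdot(A\nabla v)+\tau^2pv$ and $R=-2X\cdot\nabla v-bv$. The Rellich identity and integration by parts give
\[
\begin{split}
\int_USR=&-\int_{\p U}(X\cdot\nu)\,A\nabla v\cdot\nabla v+\int_U\left[2D^2\phi(\nabla v,\nabla v)+(b-\Delta\phi)|\nabla v|^2\right]\\
&+\tau^2\int_U\left[2D^2\phi(\nabla\phi,\nabla\phi)-(b-\Delta\phi)|\nabla\phi|^2\right]v^2\\
&+O(\delta+\tau^{-1})\int_U\left(|\nabla v|^2+\tau^2v^2\right).
\end{split}
\]
For small $\delta$, $X\cdot\nu<0$ on $\p U$, so the boundary term is nonnegative. Outside $B_{\rho/2}$, the radial eigenvalue of $D^2\phi$ is $(1+\beta)|x|^{-\beta-2}$, and the others are $-|x|^{-\beta-2}$. So there the two brackets are at least $\beta|\nabla v|^2$ and $\beta$. Since $\int(S+\tau R)^2\ge4\tau\int SR$, \eqref{carleq} follows for small $\delta$ and large $\tau$.

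\emph{Step 2: $\gamma=1$ and $A=A_1$.} Let $z\in H_0^1(U)$ solve
\[
\nabla\cdot(A_1\nabla z)-M\tau^2z=\nabla\cdot F .
\]
If $M=M(n,K)$ is large, testing with $e^{2\tau\phi}z$ gives $[z]_U^2\le C\tau\int_Ue^{2\tau\phi}|F|^2$. The function $w-z$ solves $\nabla\cdot(A_1\nabla(w-z))=f-M\tau^2z$. So it lies in $H^2(U)\cap H_0^1(U)$, and Step 1 applies to it. This gives \eqref{carleq}.

\emph{Step 3: the general case.} Let $\gamma_1$ be the mollification of $\gamma$ at the scale $1/\tau$. Then
\[
|\gamma-\gamma_1|\le C\delta\tau^{-1/2},\qquad|\nabla\gamma_1|\le C\delta\tau^{1/2}.
\]
With $G=F+(\gamma_1A_1-\gamma A)\nabla w$, we have
\[
\nabla\cdot(A_1\nabla w)=\frac{f-\nabla\gamma_1\cdot A_1\nabla w}{\gamma_1}+\frac{\nabla\gamma_1\cdot G}{\gamma_1^2}+\nabla\cdot\frac G{\gamma_1}.
\]
Step 2 gives \eqref{carleq} with the additional term $C\delta^2\tau\int_Ue^{2\tau\phi}|\nabla w|^2$ on the right. It is absorbed when $\delta$ is small.
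\end{proof}

\begin{proof}[Proof of Lemma \ref{wkb}]
Use the variables $\eta=Ny_1$ and $\xi=s/h$, and put $\s=3\delta$. Then $\gamma=\exp(\s\chi(\xi)\cos2\eta)$. We look for solutions of the forms
\[
Z(\eta,\xi)\sin y_2\quad(i=1)\qquad\text{and}\qquad e^{\sqrt{-1}\,y_1}Z(\eta,\xi)\sin N'y_2\quad(i=2).
\]
For $i=1$, $Z$ is odd and $2\pi$-periodic in $\eta$. For $i=2$, it is $\pi$-periodic. Since $1/Nh=h$, the equation $\cP u=0$ becomes
\[
h^2\gamma^{-1}\p_\xi(\gamma\p_\xi Z)=HZ,
\]
where
\[
H=-\gamma^{-1}\big(\p_\eta+\sqrt{-1}\,t\big)\gamma\big(\p_\eta+\sqrt{-1}\,t\big)+\beta-\e\gamma^{-1},\qquad\e=N^{-2}.
\]
Here $(t,\beta)=(0,(n-2)/N^2)$ for $i=1$, and $(t,\beta)=(1/N,q_{N'}^2/N^2)$ for $i=2$.

We regard $\s$, $t$, $\beta$ and $\e$ as independent parameters, close to their limits as $N\to\infty$. For each $\xi$, $H$ is self-adjoint in $L^2(\gamma\,d\eta)$. Its lowest eigenvalue $\theta^2$ is simple, isolated and close to $1$. Let $\varphi$ be the corresponding spectral projection of $\sin\eta$ (for $i=1$) or of $1$ (for $i=2$). Both $\theta>0$ and $\varphi$ are smooth in all variables and parameters. We put $p_i=N\theta$.

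Suppose that $|\xi|\le2$. For $i=1$, first order perturbation theory gives $\theta^2=1+\s+O(\s^2+N^{-2})$, because
\[
\int_0^\pi\cos2\eta\,(\cos^2\eta-\sin^2\eta)\,d\eta=\int_0^\pi\sin^2\eta\,d\eta .
\]
For $i=2$, the variational principle, with the test function $1$, gives $\theta^2=(1+\delta)^2+O(N^{-2})$. Hence $p_1-p_2\ge\delta N/3$ there.

We take
\[
Z=\exp\Big(-h^{-1}\int_0^\xi\theta\Big)\,z,\qquad z=\sum_{j=0}^{2J+4}h^jz_j,
\]
and require, with $z_{-1}=z_{-2}=0$, that
\[
(H-\theta^2)z_j=-2\theta\,\p_\xi z_{j-1}-\gamma^{-1}\p_\xi(\gamma\theta)\,z_{j-1}+\gamma^{-1}\p_\xi(\gamma\p_\xi z_{j-2}).
\]
Write $z_j=a_j(\xi)\varphi+z_j^\perp$. The $j$-th equation determines $z_j^\perp$. The solvability condition for the next one is a linear first order differential equation for $a_j$, which we solve with $a_0(0)=1$ and $a_j(0)=0$ for $j\ge1$. The $z_j$ are smooth in all variables and parameters. The error is the exponential factor times a function that is $O(h^{2J+5})$, with all its derivatives in $(\eta,\xi)$.

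On an interval where $\chi$ is constant, induction on $j$ shows that $z_j^\perp=0$ and that $a_j$ is constant. So $Z$ is an exact solution there, which will give (c).

For $i=1$, $z$ is real and vanishes at $\eta\in\pi\Z$, and $z=\sin\eta$ when $\s=0$. So $G_1=z/\sin\eta$ is $1+O(\delta)$, with all its derivatives in $(\eta,\xi)$.

For $i=2$, split $z=z_e+z_o$ into its even and odd parts in $\eta$. When $\s=0$ we have $z=1$, and when $t=0$ we have $z_o=0$. Hence $z_e=1+O(\delta)$ and $z_o=O(\delta/N)\sin\eta$, with all derivatives in $(\eta,\xi)$. The operator $\cP$ is real and commutes with $y_1\mapsto-y_1$. So we may take for $u_2$ the imaginary part of the odd part of our approximate solution. This gives
\[
G_2=\operatorname{Re}z_e+\cot y_1\operatorname{Im}z_o .
\]
The function $\cot y_1\sin Ny_1$ is a trigonometric polynomial of degree $N$, bounded by $N$. By Bernstein's inequality, $\|G_2-1\|_{C^l}\le C_{l,J}\,\delta N^l$. This proves (a), (b) and (c).
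\end{proof}

\end{document}
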